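\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\jcb}{\mathrm{jcb}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\nc}{\mathrm{nc}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\allowdisplaybreaks

\begin{document}

\title[Rank-one games and the constant $\pi/2$]{Rank-one quantum games and the sharp operator space Grothendieck constant}
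\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A semidefinite program is known to approximate the entangled value of a rank-one quantum game within a factor of $4$. We show that it does so within a factor of $\pi^2/4<2.47$, and that this is its exact worst-case ratio. In the language of operator spaces, the best constant relating the jointly completely bounded norm of a bilinear form on $C^*$-algebras to its symmetrized Haagerup norm is $\pi/2$. The upper bound adapts a rounding of Wan and Wu to operator coefficients. The lower bound comes from computing the completely bounded $L_\infty\to L_1$ norm of an alternating multiplier on a free semicircular system. As consequences, we answer a question of Regev and Vidick on quantum XOR games and prove a conjecture of Wan and Wu on irreducible subfactors.
\end{abstract}

\maketitle

\section{Introduction}

Two-player one-round games are a common language for hardness of approximation and for quantum nonlocality. A referee questions two players who cannot communicate, and then accepts or rejects their answers. If the players may share entanglement, the supremum of their winning probabilities is the \emph{entangled value} $\omega^*(G)$. For general games no algorithm approximates this number \cite{MIP}. It is therefore of interest to find classes of games for which it can be approximated, and to know how well.

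One such class was introduced by Cooney, Junge, Palazuelos and P\'erez-Garc\'ia \cite{CJPP}. In a \emph{rank-one quantum game} the referee hands two registers of a pure tripartite state to the players. When the registers come back, he tests whether the whole system is in a prescribed pure state. The class contains the coherent state exchange games of \cite{LTW}. The main theorem of \cite{CJPP} is that $\omega^*(G)$ can be efficiently approximated within a factor of $4$. This factor is the square of the constant $2$ in the operator space Grothendieck inequality of Pisier and Shlyakhtenko \cite{PS} and Haagerup and Musat \cite{HM}.

Regev and Vidick \cite{RV} wrote the approximating quantity as a semidefinite program and obtained the same constant $2$ for the entangled bias of quantum XOR games. The largest gap they could exhibit was very close to $1$, and they asked for a better one. To our knowledge, the upper bounds $4$ and $2$ have not been improved since. For the noncommutative Grothendieck inequality, which involves no entanglement, the constant $2$ is optimal \cite{HI}, and any better approximation is NP-hard \cite{BRS}.

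The work closest to ours in method concerns a different problem. Wan and Wu \cite[Theorem 3.1]{WW} recently proved that every bimodule map $S$ of an irreducible inclusion of finite factors satisfies $\|S\|_{2\to2}\le\frac\pi2\|S\|_{\infty\to1}$. They do so by applying the functions $t/2\pm i\sqrt{1-t^2/4}$ to the singular values of a circular element. They also show that $9\pi^2/64$ is the best constant for positive $S$, and they conjecture that $\pi/2$ is the best constant in general. These constants are studied further in \cite{Fus}.

In this paper we determine the exact approximation ratio of the semidefinite program. The upper bound combines the rounding functions of \cite{WW} with random matrices and with the embezzlement reduction of \cite{RV2}. The main new ingredient is the estimate behind the matching lower bound.

\subsection{Summary of results}

\subsubsection{Approximating the entangled value}

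Let $\omega_\sdp(G)$ denote the efficiently computable quantity of \cite{CJPP,RV}, which is recalled in Section \ref{sec:connections}.

\begin{theorem}\label{thm:games}
Every rank-one quantum game $G$ satisfies
\[
\omega^*(G)\le\omega_\sdp(G)\le\frac{\pi^2}{4}\,\omega^*(G).
\]
In particular, for each $\varepsilon>0$ the entangled value can be approximated in polynomial time within a factor of $\pi^2/4+\varepsilon$. Moreover, for each $\varepsilon>0$ there is a game with $\omega_\sdp(G)>(\pi^2/4-\varepsilon)\,\omega^*(G)$.
\end{theorem}

The last assertion concerns this particular program. We prove no computational hardness result, and we give no bound on the dimension of the nearly extremal games.

\subsubsection{The best constant in Grothendieck's inequality}

Theorem \ref{thm:games} follows from a statement on bilinear forms. The norms in it are defined in Section \ref{sec:os}.

\begin{theorem}\label{thm:GT}
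Let $u$ be a bounded bilinear form on a pair of unital $C^*$-algebras.
\begin{enumerate}
\item[1.] We have $\|u\|_\jcb\le\|u\|_\mu\le\frac\pi2\|u\|_\jcb$.
\item[2.] If the algebras are matrix algebras, then $\|u\|_\tb\le\|u\|_\nc\le\frac\pi2\|u\|_\tb$.
\end{enumerate}
In both parts $\pi/2$ is optimal, already for Hermitian forms on matrix algebras.
\end{theorem}

\subsubsection{A multiplier on free semicircular systems}

Optimality is witnessed by the operator $T$ that multiplies the free chaos of degree $2k+1$ by $(-1)^k$ and annihilates the even degrees. Its norm on $L_2$ is $1$. We show in Theorem \ref{thm:T} that its completely bounded norm from $L_\infty$ to $L_1$ is $2/\pi$, for any number of generators.

The choice of $T$ is modelled on K\"onig's bilinear form for Gaussian variables, which was proposed as an extremizer for the real Grothendieck inequality. Braverman, Makarychev, Makarychev and Naor \cite{BMMN} showed that the norm of that form is larger in two variables than in one. In the free setting a reflection symmetry of planar diagrams prevents this. Theorem \ref{thm:T} also gives the conjecture of Wan and Wu (Corollary \ref{cor:WW}).

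\subsection{Structure of the paper}

Section \ref{sec:os} contains the definitions and the results on operator spaces that we quote. Section \ref{sec:connections} relates them to games and deduces Theorem \ref{thm:games} from Theorem \ref{thm:GT}. The upper bounds are proved in Section \ref{sec:upper} and their optimality in Section \ref{sec:lower}. Section \ref{sec:apps} treats quantum XOR games and subfactors.

\section{Operator spaces}\label{sec:os}

We refer to \cite{Pisier} for background. Throughout, $A$ and $B$ are unital $C^*$-algebras. We write $e_{pq}$ for the matrix units of $M_d$, $\Tr$ for the usual trace and $\tr_d=\Tr/d$.

\subsection{Jointly completely bounded forms}

Let $u:A\times B\to\C$ be bilinear. For $X\in M_d(A)$ and $Y\in M_d(B)$ put
\[
u_d(X,Y)=\sum_{p,q,k,l}u(X_{pq},Y_{kl})\,e_{pq}\otimes e_{kl}.
\]
The \emph{jointly completely bounded norm} is $\|u\|_\jcb=\sup_d\|u_d\|$. Take Schmidt decompositions of two test vectors in $\C^d\otimes\C^d$ and absorb the local unitaries into $X$ and $Y$. This gives
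\begin{equation}\label{eq:jcb}
\|u\|_\jcb=\sup\Big|\sum_{p,q=1}^d\lambda_p\kappa_q\,u(X_{pq},Y_{pq})\Big|,
\end{equation}
where $d$ is arbitrary, $X$ and $Y$ are contractions, and $\lambda,\kappa\in\R_+^d$ are unit vectors. Restricting to $\lambda_p=\kappa_q=d^{-1/2}$ defines the \emph{tracially bounded norm} $\|u\|_\tb$.

Neither norm increases when the arguments of $u$ are composed with complete contractions. For $u\in A^*\otimes B^*$, the number $\|u\|_\jcb$ is the minimal operator space tensor norm of $u$. We call $u$ \emph{Hermitian} if $u(a^*,b^*)=\overline{u(a,b)}$ for all $a,b$.

\subsection{The symmetrized Haagerup norm}

For $z\in A\otimes B$ let
\[
\|z\|_h=\inf\Big\|\sum x_ix_i^*\Big\|^{\frac12}\Big\|\sum y_i^*y_i\Big\|^{\frac12},\qquad
\|z\|_{h^t}=\inf\Big\|\sum x_i^*x_i\Big\|^{\frac12}\Big\|\sum y_iy_i^*\Big\|^{\frac12},
\]
with infima over the finite representations $z=\sum x_i\otimes y_i$. The \emph{symmetrized Haagerup norm} of $u$ is
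\[
\|u\|_\mu=\sup\big\{|u(z)|:\ \|z\|_h\le1,\ \|z\|_{h^t}\le1\big\}.
\]
A finite family $(x_i)$ will be called \emph{admissible} if $\sum x_ix_i^*\le1$ and $\sum x_i^*x_i\le1$, and \emph{normalized} if both sums equal $1$. We set
\[
\|u\|_\nc=\sup\Big\{\Big|\sum u(x_i,y_i)\Big|:\ (x_i),(y_i)\text{ admissible}\Big\}.
\]
The tensor in \eqref{eq:jcb} can be written as $\sum\lambda_pX_{pq}\otimes\kappa_qY_{pq}$ or as $\sum\kappa_qX_{pq}\otimes\lambda_pY_{pq}$. The first expression bounds its $h$ norm by $1$ and the second bounds its $h^t$ norm by $1$. Thus
\begin{equation}\label{eq:easy}
\|u\|\le\|u\|_\tb\le\|u\|_\jcb\le\|u\|_\mu,\qquad \|u\|_\tb\le\|u\|_\nc\le\|u\|_\mu .
\end{equation}

\begin{remark}
By the Hahn--Banach theorem, $\|u\|_\mu$ is the least value of $c_1+c_2$ over decompositions $u=u_1+u_2$ with $|u_1(z)|\le c_1\|z\|_h$ and $|u_2(z)|\le c_2\|z\|_{h^t}$. Haagerup and Musat \cite{HM} obtain $\max(c_1,c_2)\le\|u\|_\jcb$, and they show that this bound on the maximum is sharp. Theorem \ref{thm:GT} gives the sharp bound on the sum, which is the quantity used in \cite{CJPP,RV}.
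\end{remark}

\subsection{Three known theorems}

The first is the noncommutative Grothendieck inequality. We use it only to control error terms.

\begin{theorem}[\cite{Haa}]\label{thm:ncGT}
For every bounded bilinear form $u$ there are states $f_1,f_2$ on $A$ and $g_1,g_2$ on $B$ such that
\[
|u(a,b)|\le\|u\|\big(f_1(a^*a)+f_2(aa^*)\big)^{\frac12}\big(g_1(b^*b)+g_2(bb^*)\big)^{\frac12}.
\]
\end{theorem}

The second is contained in \cite[Theorem 1]{RV2}, where $\xi$ is an embezzling state.

\begin{theorem}[\cite{RV2}]\label{thm:RV}
Let $x_i\in A$, $y_i\in B$ and $t_i>0$ be finite families such that
\begin{equation}\label{eq:four}
\sum x_ix_i^*\le1,\quad\sum t_i^2x_i^*x_i\le1,\quad\sum y_i^*y_i\le1,\quad\sum t_i^{-2}y_iy_i^*\le1.
\end{equation}
For every bilinear form $u$ and $\varepsilon>0$ there are $d$ and a unit vector $\xi\in\C^d\otimes\C^d$ such that the form $v(X,Y)=\langle\xi,u_d(X,Y)\xi\rangle$ on $M_d(A)\times M_d(B)$ satisfies
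\[
\|v\|_\nc\ge\Big|\sum u(x_i,y_i)\Big|-\varepsilon .
\]
\end{theorem}

It is immediate from the definition that $\|v\|_\jcb\le\|u\|_\jcb$. The third result is the local reflexivity of preduals.

\begin{theorem}[\cite{EJR}]\label{thm:EJR}
Let $\cR$ be a von Neumann algebra and $F$ a finite-dimensional operator space. Every complete contraction $F\to\cR^*$ is a point-weak$^*$ limit of complete contractions $F\to\cR_*$.
\end{theorem}

\section{Connections with games}\label{sec:connections}

A rank-one quantum game $G$ is given by unit vectors $|\psi\rangle,|\gamma\rangle\in\C^n\otimes\C^n\otimes\mathcal H_C$. The referee prepares $|\psi\rangle$ and gives one of the first two registers to each player. The players act locally on these registers and on a shared finite-dimensional state. They win if the three registers then pass the test $|\gamma\rangle\langle\gamma|$. Put
\[
M=\Tr_C|\psi\rangle\langle\gamma|,\qquad u_M(a,b)=\Tr\big(M(a\otimes b)\big).
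\]
By \cite[Proposition 3.1 and Theorem 3.2]{CJPP}, every matrix $M$ of trace norm at most $1$ arises in this way, and
\begin{equation}\label{eq:value}
\omega^*(G)=\|u_M\|_\jcb^2 .
\end{equation}

We define $\omega_\sdp(G)=\|u_M\|_\mu^2$. The norm $\|u_M\|_\mu$ can be computed from $M$ to any fixed additive precision in polynomial time \cite[Section 5]{CJPP}, and it is the value of a semidefinite program \cite{RV}. It dominates the modulus of every entry of $M$. After rescaling $M$, additive precision therefore gives relative precision.

\begin{proof}[Proof of Theorem \ref{thm:games} from Theorem \ref{thm:GT}]
The inequalities follow by squaring part 1 and using \eqref{eq:value}. Every bilinear form on $M_n\times M_n$ is a multiple of the form of a game, so optimality carries over as well.
\end{proof}

\section{Approximating the entangled value}\label{sec:upper}

The inequalities of Theorem \ref{thm:GT} will be reduced to the following special case.

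\begin{prop}\label{prop:round}
Let $u$ be a bounded bilinear form on $A\times B$, and let $(x_i)$ and $(y_i)$ be normalized families. Then
\[
\Big|\sum u(x_i,y_i)\Big|\le\frac\pi2\|u\|_\tb .
\]
\end{prop}

Let us first describe the idea. We attach independent Gaussian matrices to the $x_i$ and their conjugates to the $y_i$, as in the proof of Grothendieck's inequality for exact operator spaces (see \cite{RV2}). Since the families are normalized, the two resulting sums have asymptotically the singular values of a circular element. Following \cite{WW}, we complete one half of each sum to a contraction in two ways. In the difference of the two resulting strategies, every surviving term is linear in one player's operator and can be evaluated exactly.

\subsection{Rounding normalized families}

Let $d\sigma(t)=\frac1{2\pi}\sqrt{4-t^2}\,dt$ on $[-2,2]$. Its moment of order $2j$ is the number of noncrossing pairings of $2j$ points.

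For an element $C$ of a $C^*$-algebra and a continuous odd function $f:\R\to\C$, let $f[C]$ be the upper right corner of $f\big(\begin{smallmatrix}0&C\\C^*&0\end{smallmatrix}\big)$. For $f(t)=t^{2j+1}$ this is $C(C^*C)^j$. In general
\begin{equation}\label{eq:calc}
f[C]^*f[C]=|f|^2\big(\sqrt{C^*C}\big),\qquad f[C]f[C]^*=|f|^2\big(\sqrt{CC^*}\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Put $S=\sum u(x_i,y_i)$. Let $g_i$ be independent $N\times N$ matrices whose entries are independent centered complex Gaussians of variance $1/N$. Define
\[
C=\sum x_i\otimes g_i,\qquad D=\sum y_i\otimes\overline{g_i},
\]
where the bar is entrywise conjugation. For random elements $X$ of $M_N(A)$ and $Y$ of $M_N(B)$, write
\begin{gather*}
\EE_NX=\EE(\id\otimes\tr_N)(X),\qquad
\nu_N(X)=\max\big(\|\EE_NX^*X\|,\|\EE_NXX^*\|\big)^{\frac12},\\
\beta_N(X,Y)=\frac1N\,\EE\sum_{p,q}u(X_{pq},Y_{pq}).
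\end{gather*}
If $X$ and $Y$ are contractions, then $|\beta_N(X,Y)|\le\|u\|_\tb$. For general $X$ and $Y$, Theorem \ref{thm:ncGT} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cont}
|\beta_N(X,Y)|\le2\|u\|\,\nu_N(X)\,\nu_N(Y).
\end{equation}

\emph{Step 1: moments.} By \cite{Voi}, the expected normalized trace of a word in the $g_i$ and $g_i^*$ converges as $N\to\infty$. The limit is the number of noncrossing pairings of its letters in which every pair consists of some $g_i$ and the corresponding $g_i^*$.

Hence $\EE_N(C^*C)^j$ converges in norm to a sum over the noncrossing pairings of $2j$ points. A pairing contributes the sum of $x_{i_1}^*x_{i_2}\cdots x_{i_{2j-1}}^*x_{i_{2j}}$ over the indices that are constant on its pairs. Some pair joins neighbours, and summing over its index removes it, because $\sum x_i^*x_i=\sum x_ix_i^*=1$. The remaining word is again alternating, so by induction each pairing contributes $1$. The same holds for $(CC^*)^j$.

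In $C(C^*C)^j(1\otimes g_i^*)$ the partner of the last letter has coefficient $x_i$. Every other pair lies on one side of that partner and is removed as before. Thus, for even polynomials $q$ and odd polynomials $p$, we have the norm limits
\begin{gather}
\lim_N\EE_N\,q\big(\sqrt{C^*C}\big)=\lim_N\EE_N\,q\big(\sqrt{CC^*}\big)=\Big(\int q\,d\sigma\Big)1,\label{eq:even}\\
\lim_N\EE_N\big(p[C](1\otimes g_i^*)\big)=\Big(\int t\,p(t)\,d\sigma\Big)x_i.\label{eq:odd}
\end{gather}
The same statements hold for $D$, with $y_i$ and $\overline{g_i}$.

\emph{Step 2: continuous functions.} Let $f$ be continuous, odd and of polynomial growth. For each $\varepsilon>0$ there is an even polynomial $q$ with $q\ge|f|^2$ on $\R$ and $\int q\,d\sigma\le\int|f|^2d\sigma+\varepsilon$. To obtain it, approximate $|f|^2$ from above on $[-3,3]$ and add $(2t/5)^{2L}$ with $L$ large. By \eqref{eq:calc} and \eqref{eq:even},
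\begin{equation}\label{eq:L2}
\limsup_N\nu_N(f[C])\le\|f\|_{L_2(\sigma)},\qquad\limsup_N\nu_N(f[D])\le\|f\|_{L_2(\sigma)}.
\end{equation}

Next, $\beta_N(X,D)=\sum_iu\big(\EE_N(X(1\otimes g_i^*)),y_i\big)$. So \eqref{eq:odd} gives $\beta_N(p[C],D)\to S\int tp\,d\sigma$ for every odd polynomial $p$. By symmetry $\beta_N(C,p[D])$ has the same limit.

Let $\ell(t)=\max(-1,\min(1,t/2))$, which equals $t/2$ in $L_2(\sigma)$. Odd polynomials are dense among the odd functions in $L_2(\sigma)$. It follows from \eqref{eq:cont} and \eqref{eq:L2} that
\begin{equation}\label{eq:cross}
\lim_N\beta_N(f[C],\ell[D])=\lim_N\beta_N(\ell[C],f[D])=\frac S2\int tf(t)\,d\sigma .
\end{equation}

\emph{Step 3: the two strategies.} Let $f$ be real, continuous and odd, with $\ell^2+f^2\le1$. Then $X_\pm=(\ell\pm if)[C]$ and $Y_\pm=(\ell\pm if)[D]$ are contractions. By bilinearity,
\[
\beta_N(X_+,Y_+)-\beta_N(X_-,Y_-)=2i\big(\beta_N(f[C],\ell[D])+\beta_N(\ell[C],f[D])\big).
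\]
The left side has modulus at most $2\|u\|_\tb$. By \eqref{eq:cross}, $|S\int tf\,d\sigma|\le\|u\|_\tb$. Now let $f$ tend pointwise to $\operatorname{sign}(t)\sqrt{1-\ell(t)^2}$. The integral tends to
\[
\frac1{2\pi}\int_0^2t(4-t^2)\,dt=\frac2\pi ,
\]
and the proposition follows.
\end{proof}

\subsection{Reduction to normalized families}

\begin{proof}[Proof of the inequalities in Theorem \ref{thm:GT}]
The lower bounds are in \eqref{eq:easy}. Let $(x_i)$ and $(y_i)$ be admissible, and put
\[
P=1-\sum x_ix_i^*,\qquad Q=1-\sum x_i^*x_i.
\]
We will enlarge $(x_i)$ to a normalized family and give each new element the partner $0$. The family $(y_i)$ is enlarged in the same way. This does not change $\sum u(x_i,y_i)$.

In a matrix algebra we have $\Tr P=\Tr Q$. If this number is zero, there is nothing to add. Otherwise we adjoin the elements $(\Tr P)^{-1/2}P^{1/2}e_{pq}Q^{1/2}$; a similar completion is used in \cite{NRV}. Proposition \ref{prop:round} now gives part 2.

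In general, multiply both families by $\sqrt{1-1/n}$ with $n\ge2$, so that $1/n\le P,Q\le1$. The elements
\[
P'=\frac{P-Q/n}{1-n^{-2}},\qquad Q'=\frac{Q-P/n}{1-n^{-2}}
\]
are positive, with $P'+Q'/n=P$ and $Q'+P'/n=Q$. Choose isometries $v_1,\dots,v_n$ on $\ell_2$ with $\sum v_jv_j^*=1$. Then the elements
\[
x_i\otimes1,\qquad (P'/n)^{1/2}\otimes v_j^*,\qquad (Q'/n)^{1/2}\otimes v_j
\]
form a normalized family in $A\otimes_{\min}B(\ell_2)$. Compose both arguments of $u$ with the slice map $\id\otimes\varphi$, where $\varphi$ is a state on $B(\ell_2)$. This does not increase $\|u\|_\jcb$. Applying Proposition \ref{prop:round} and letting $n\to\infty$, we obtain
\begin{equation}\label{eq:ncjcb}
\|u\|_\nc\le\frac\pi2\|u\|_\jcb
\end{equation}
for every bounded form on unital $C^*$-algebras.

Finally, let $\|z\|_h<1$ and $\|z\|_{h^t}<1$. We recall the standard way to bring $z$ to the form \eqref{eq:four} (cf.\ \cite{PS}). Write $z=\sum x_i\otimes y_i=\sum x_j'\otimes y_j'$ with
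\[
\sum x_ix_i^*\le1,\quad\sum y_i^*y_i\le1,\quad\sum (x_j')^*x_j'\le1,\quad\sum y_j'(y_j')^*\le1 .
\]
Regard $x$ as a row and $y$ as a column. For a scalar unitary matrix $U$, the substitution $(x,y)\mapsto(xU,U^*y)$ preserves $z$ and these sums, and likewise for $(x',y')$. If a family is linearly dependent, such a substitution makes one of its members zero, and that term can be dropped.

We may therefore assume that all four families are linearly independent. They then have the same length, and $x'=xJ$, $y'=J^{-1}y$ for an invertible scalar matrix $J$. By the singular value decomposition, two more substitutions make $J$ diagonal with entries $t_i>0$. Now \eqref{eq:four} holds. Theorem \ref{thm:RV} and \eqref{eq:ncjcb} give
\[
|u(z)|-\varepsilon\le\|v\|_\nc\le\frac\pi2\|v\|_\jcb\le\frac\pi2\|u\|_\jcb
\]
for every $\varepsilon>0$. This proves part 1.
\end{proof}

\section{Optimality of the constant}\label{sec:lower}

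\subsection{Free semicircular systems and the multiplier}

Let $I$ be a nonempty finite or countable alphabet. The full Fock space has an orthonormal basis $(e_w)$ indexed by the words in $I$. Put $l_je_w=e_{jw}$ and $s_j=l_j+l_j^*$. The $s_j$ generate a $*$-algebra $\cP$ and a von Neumann algebra $\Gamma=\Gamma_I$, on which $\tau(x)=\langle e_\emptyset,xe_\emptyset\rangle$ is a faithful trace.

We identify $x\in\Gamma$ with $xe_\emptyset$. The Fock space is then $L_2(\Gamma)$, and the $e_w$ form a basis of $\cP$. We have $e_w^*=e_{\bar w}$, where $\bar w$ is the reversed word. We use three standard facts; see \cite[Section 5.3]{BS}, \cite[Section 1]{KNPS} and \cite[Section 2]{BKS}.
\begin{enumerate}
\item[(F1)] $e_we_v=\sum_{k\ge0}e_w\circ_ke_v$. Here $e_w\circ_ke_v=e_{w'v'}$ if $w=w'z$ and $v=\bar zv'$ with $|z|=k$, and $e_w\circ_ke_v=0$ otherwise.
\item[(F2)] $\tau(e_{w_1}\cdots e_{w_r})$ is the number of noncrossing pairings of the letters of $w_1\cdots w_r$ in which each pair joins equal letters from two different blocks $w_i$, $w_j$.
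\item[(F3)] For $-1\le r\le1$, the formula $O_re_w=r^{|w|}e_w$ defines a unital completely positive trace-preserving map on $\Gamma$. The map $O_{-1}$ is a $*$-automorphism.
\end{enumerate}

Maps on $\Gamma$ or $L_2(\Gamma)$ act entrywise on matrices. An element $x$ is \emph{odd} if $O_{-1}x=-x$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ on $M_d(\Gamma)$ refer to the trace $\tau_d=\Tr\otimes\tau$. We write $E=\id\otimes\tau$ for the orthogonal projection onto $M_d$, and $x^\circ=x-Ex$.

Define a contraction $T$ on $L_2(\Gamma)$ by
\[
Te_w=\begin{cases}(-1)^ke_w&\text{if }|w|=2k+1,\\0&\text{if }|w|\text{ is even.}\end{cases}
\]
It commutes with the adjoint operation. This section rests on the following estimate.

\begin{theorem}\label{thm:T}
For all $d\ge1$, $X\in M_d(\Gamma)$ and $a,b\in M_d$,
\[
\|a\,T(X)\,b\|_1\le\frac2\pi\,\|a\|_2\,\|b\|_2\,\|X\| .
\]
\end{theorem}

The constant can be seen with one generator $s$ and $d=1$. In the variable $s=2\cos\theta$, the word of length $n$ is the function $\sin((n+1)\theta)/\sin\theta$. For odd $f$ it follows that
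\[
(Tf)(2\cos\theta)=\cot\theta\;f(2\sin\theta),\qquad0<\theta<\pi/2 .
\]
If $|f|=1$, then $\|Tf\|_1=\frac4\pi\int_0^{\pi/2}\cot\theta\sin^2\theta\,d\theta=\frac2\pi$. So the constant is attained.

With several generators we replace this formula by an orthogonality relation. The relation yields a resolvent estimate, and integrating that estimate twice gives the theorem.

\subsection{An orthogonality relation}

Define a second product on $\cP$ by
\[
e_w\star e_v=\sum_k(-1)^ke_w\circ_ke_v,
\]
and extend it to $M_d(\cP)$ by multiplying the matrix coefficients. Let $\Lambda$ be the unitary on $L_2(\Gamma)$ given by $\Lambda e_w=i^{|w|}e_w$. Since $e_w\circ_ke_v$ has degree $|w|+|v|-2k$, we have
\begin{equation}\label{eq:star}
x\star y=\Lambda^{-1}(\Lambda x\cdot\Lambda y).
\end{equation}

\begin{lemma}\label{lem:reflection}
Let $x,y\in M_d(\cP)$ be odd and self-adjoint. Then
\[
E(x\star y)=-E(xy)\qquad\text{and}\qquad\operatorname{Re}\tau_d\big((xy)(x\star y)\big)=0 .
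\]
\end{lemma}

\begin{proof}
A constant term arises in $e_w\circ_ke_v$ only when $k=|w|=|v|$. This number is odd, which gives the first identity.

For the second, write $x=\sum x_w\otimes e_w$ and $y=\sum y_w\otimes e_w$. The sums run over words of odd length, and $x_{\bar w}=x_w^*$, $y_{\bar w}=y_w^*$. A \emph{diagram} $\Delta$ is a quadruple $(w_1,w_2,w_3,w_4)$ of words of odd length, together with a pairing as in (F2). Let $n_{ij}(\Delta)$ be the number of pairs joining blocks $i$ and $j$, and put
\[
c(\Delta)=\Tr(x_{w_1}y_{w_2}x_{w_3}y_{w_4}).
\]

Suppose that $n_{34}=k$. There are no crossings and no pairs inside a block, so these $k$ pairs join the last $k$ letters of $w_3$ to the first $k$ letters of $w_4$, in nested order. Deleting them and applying (F2) to three blocks shows that $\tau(e_{w_1}e_{w_2}(e_{w_3}\circ_ke_{w_4}))$ counts the pairings with $n_{34}=k$. Therefore
\begin{equation}\label{eq:diagrams}
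\tau_d\big((xy)(x\star y)\big)=\sum_\Delta(-1)^{n_{34}(\Delta)}c(\Delta),
\end{equation}
and only finitely many terms are nonzero.

Draw the four blocks around a circle and the pairs as disjoint chords. Reflecting the picture gives two involutions on diagrams, which act on the words by
\begin{align*}
\rho&:(w_1,w_2,w_3,w_4)\mapsto(\bar w_1,\bar w_4,\bar w_3,\bar w_2),\\
\rho'&:(w_1,w_2,w_3,w_4)\mapsto(\bar w_3,\bar w_2,\bar w_1,\bar w_4).
\end{align*}
Both preserve $n_{13}$. By self-adjointness and cyclicity of the trace, both replace $c(\Delta)$ by its complex conjugate. Moreover,
\[
n_{34}(\rho\Delta)=n_{23}(\Delta),\qquad n_{34}(\rho'\Delta)=n_{14}(\Delta).
\]

If $n_{13}=0$, then $n_{23}+n_{34}=|w_3|$ is odd, so $\rho$ changes the parity of $n_{34}$. If $n_{13}>0$, then $n_{24}=0$ because chords do not cross. In that case $n_{14}+n_{34}=|w_4|$ is odd, so $\rho'$ changes the parity of $n_{34}$.

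Using $\rho$ in the first case and $\rho'$ in the second defines an involution of the set of all diagrams. It shows that the sum \eqref{eq:diagrams} equals minus its complex conjugate.
\end{proof}

\subsection{A resolvent estimate}

\begin{lemma}\label{lem:resolvent}
Let $X\in M_d(\cP)$ be an odd self-adjoint contraction, and let $P\in M_d$ be positive definite. Put
\[
W=TX,\qquad V=P^{-1/2}WP^{-1/2},\qquad H=V^2(1+V^2)^{-1}.
\]
Then $\tau_d(P^{-1}H)\le\Tr\big(P^{-1}(1+P)^{-2}\big)$.
\end{lemma}

\begin{proof}
The element $W$ is an odd self-adjoint polynomial. Since $X$ is odd, $W=-i\Lambda X$, and so $\Lambda W=iX$. By \eqref{eq:star},
\[
W\star y=i\Lambda^{-1}(X\cdot\Lambda y).
\]
This formula extends $y\mapsto W\star y$ continuously to $L_2$. The unitary $\Lambda$ commutes with multiplication by scalar matrices and $\|X\|\le1$, so
\begin{equation}\label{eq:contr}
\|(W\star y)P^{1/2}\|_2\le\|yP^{1/2}\|_2 .
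\end{equation}

Put
\[
\eta=P^{-1/2}V(1+V^2)^{-1}P^{-1/2},\qquad Z=W\star\eta,\qquad K=EH.
\]
Then $K$ is a self-adjoint matrix and $W\eta=P^{1/2}HP^{-1/2}$. Approximating $t/(1+t^2)$ by real odd polynomials shows that $\eta$ is a norm limit of odd self-adjoint elements of $M_d(\cP)$. Hence Lemma \ref{lem:reflection} holds for the pair $(W,\eta)$. It gives
\[
EZ=-P^{1/2}KP^{-1/2},\qquad\operatorname{Re}\tau_d\big(HP^{-1/2}ZP^{1/2}\big)=0 .
\]
Separating the constant parts of $H$ and $Z$, we obtain
\begin{equation}\label{eq:CS}
2\Tr K^2=2\operatorname{Re}\tau_d\big(H^\circ P^{-1/2}Z^\circ P^{1/2}\big)\le\|H^\circ P^{-1/2}\|_2^2+\|Z^\circ P^{1/2}\|_2^2 .
\end{equation}

By orthogonality, the first term on the right is
\[
\|H^\circ P^{-1/2}\|_2^2=\tau_d(P^{-1}H^2)-\Tr(P^{-1}K^2).
\]
For the second we also use \eqref{eq:contr} and the identity $V^2(1+V^2)^{-2}=H-H^2$:
\[
\|Z^\circ P^{1/2}\|_2^2\le\|\eta P^{1/2}\|_2^2-\|P^{1/2}K\|_2^2=\tau_d\big(P^{-1}(H-H^2)\big)-\Tr(PK^2).
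\]
The terms containing $H^2$ cancel in the sum. With $Q=P+2+P^{-1}=P^{-1}(1+P)^2$, inequality \eqref{eq:CS} becomes
\[
\Tr(QK^2)\le\Tr(P^{-1}K).
\]
On the other hand, expanding $\|Q^{1/2}K-Q^{-1/2}P^{-1}\|_2^2\ge0$ gives
\[
2\Tr(P^{-1}K)\le\Tr(QK^2)+\Tr(Q^{-1}P^{-2}).
\]
Together these yield $\Tr(P^{-1}K)\le\Tr(Q^{-1}P^{-2})$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
First let $X$ and $W$ be as in Lemma \ref{lem:resolvent}. Write $V_P$ and $H_P$ to show the dependence on $P$, and set
\[
F(P)=\tfrac12\,\tau_d\log(1+V_P^2).
\]
Along the ray $P+t$ we have
\[
\frac d{dt}V_{P+t}=-\frac12\big((P+t)^{-1}V_{P+t}+V_{P+t}(P+t)^{-1}\big).
\]
Differentiating under the trace therefore gives
\[
\frac d{dt}F(P+t)=-\tau_d\big((P+t)^{-1}H_{P+t}\big).
\]
Also $F(P+t)\to0$ as $t\to\infty$. Integrating Lemma \ref{lem:resolvent} along the ray, we find
\[
F(P)\le\Tr\chi(P),\qquad\text{where }\chi(p)=\int_p^\infty\frac{dt}{t(1+t)^2}.
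\]
Note that $\int_0^\infty\chi(p)\,dp=\int_0^\infty(1+t)^{-2}dt=1$.

Let $h\in M_d$ be positive definite. For $P=sh^{-2}$ with $s>0$ we have $V_P=hWh/s$. Every real number $v$ satisfies $|v|=\frac1\pi\int_0^\infty\log(1+v^2/s^2)\,ds$. Hence
\begin{equation}\label{eq:sa}
\|hWh\|_1=\frac2\pi\int_0^\infty F(sh^{-2})\,ds\le\frac2\pi\int_0^\infty\Tr\chi(sh^{-2})\,ds=\frac2\pi\Tr h^2 .
\end{equation}

Now let $X\in M_d(\Gamma)$ be any contraction. By the Kaplansky density theorem and the $L_2$ continuity of $T$, we may assume that $X\in M_d(\cP)$. We may also assume that $X$ is odd, since $(X-O_{-1}X)/2$ is a contraction with the same image under $T$. By polar decomposition, continuity and homogeneity, we may take $a$ and $b$ positive definite with $\|a\|_2=\|b\|_2=1$.

Apply \eqref{eq:sa} in dimension $2d$ to the contraction $\big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big)$ and to $h=\big(\begin{smallmatrix}a&0\\0&b\end{smallmatrix}\big)$. The left side is $2\|aT(X)b\|_1$ and the right side is $4/\pi$.
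\end{proof}

\subsection{Passing to finite dimensions}

In view of \eqref{eq:easy}, the next statement completes the proof of Theorem \ref{thm:GT}.

\begin{prop}\label{prop:finite}
For every $\varepsilon>0$ there are $n$ and a Hermitian bilinear form $v$ on $M_n\times M_n$ with $\|v\|_\jcb\le\frac2\pi+\varepsilon$ and $\|v\|_\nc\ge1-\varepsilon$.
\end{prop}

\begin{proof}
Take $I=\{1,\dots,m\}$ and put $c=(1+\sqrt m)^2$. The columns $(l_j)_j$ and $(l_j^*)_j$ have norms $\sqrt m$ and $1$, so $\sum s_j^2\le c$. Choose $m$, then $0<r<1$, then an integer $L\ge1$, so that
\[
rm/c>1-\varepsilon,\qquad r^L\le\varepsilon .
\]
Let $T'$ agree with $TO_r$ on words of length at most $L$ and vanish on longer words. It has finite rank, and $\|T'-TO_r\|_{2\to2}\le\varepsilon$.

Let $\cR=\prod_{N\ge1}M_N$ be the von Neumann algebra of bounded sequences of matrices. Let $\vartheta$ be its quotient map onto the tracial ultraproduct along a free ultrafilter. By \cite{Voi}, $\Gamma$ embeds in this ultraproduct with its trace preserved. Composing $\vartheta$ with the trace-preserving conditional expectation gives a unital completely positive map $\Phi:\cR\to\Gamma$. Define a finite-rank form on $\cR\times\cR$ by
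\[
u(a,b)=\tau\big(T'(\Phi(a))\,\Phi(b^t)\big),
\]
where $b^t$ is the transpose in each coordinate.

\emph{The jointly completely bounded norm.} Take $X,Y,\lambda,\kappa$ as in \eqref{eq:jcb}, and regard $\lambda$ and $\kappa$ as diagonal matrices. Put $X'_{pq}=\Phi(X_{pq})$ and $Y'_{qp}=\Phi((Y_{pq})^t)$. Then $X'$ and $Y'$ are contractions, the latter because it is the image under $\Phi$ of the full transpose of $Y$. The sum in \eqref{eq:jcb} equals $\tau_d(\lambda T'(X')\kappa Y')$.

With $TO_r$ in place of $T'$, this number has modulus at most $2/\pi$, by Theorem \ref{thm:T} and (F3). The error made in the replacement is at most
\[
\varepsilon\sum_{p,q}\lambda_p\kappa_q\|X'_{pq}\|_2\|Y'_{qp}\|_2
\le\varepsilon\Big(\sum_{p,q}\lambda_p^2\|X'_{pq}\|_2^2\Big)^{\frac12}\Big(\sum_{p,q}\kappa_q^2\|Y'_{qp}\|_2^2\Big)^{\frac12}\le\varepsilon .
\]
Thus $\|u\|_\jcb\le2/\pi+\varepsilon$.

\emph{Admissible families.} Lift each $s_j$ to a self-adjoint $\tilde s_j\in\cR$. Put $R=\sum\tilde s_j^{\,2}$ and, by functional calculus, $k=(c/\max(R,c))^{1/2}$. Then $0\le k\le1$, $\vartheta(k)=1$ and $kRk\le c$. The self-adjoint elements
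\[
x_j=c^{-1/2}k\tilde s_jk,\qquad y_j=x_j^t
\]
satisfy $\sum x_j^2\le c^{-1}kRk\le1$, and hence also $\sum y_j^2\le1$. Since $\Phi(x_j)=c^{-1/2}s_j$,
\[
\sum_ju(x_j,y_j)=rm/c>1-\varepsilon .
\]

\emph{Truncation.} We have $u\in F\otimes F$ for a finite-dimensional subspace $F\subset\cR^*$. Theorem \ref{thm:EJR} gives complete contractions $\varphi_\alpha:F\to\cR_*$ that converge point-weak$^*$ to the inclusion. The forms $u_\alpha=(\varphi_\alpha\otimes\varphi_\alpha)(u)$ converge to $u$ pointwise. They satisfy $\|u_\alpha\|_\jcb\le\|u\|_\jcb$, because complete contractions do not increase the minimal tensor norm. Fix $\alpha$ with
\[
\operatorname{Re}\sum_j u_\alpha(x_j,y_j)>1-\varepsilon.
\]

The form $u_\alpha$ is a finite sum of products of normal functionals. So this inequality persists when $x_j$ and $y_j$ are cut down to $\bigoplus_{N\le N_0}M_N$ with $N_0$ large. Regard that algebra as the block diagonal of some $M_n$, and compose both arguments of $u_\alpha$ with the conditional expectation onto it. We obtain a form $v_0$ on $M_n\times M_n$ with $\|v_0\|_\jcb\le2/\pi+\varepsilon$.

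The form $(a,b)\mapsto\overline{v_0(a^*,b^*)}$ has the same jointly completely bounded norm. Let $v$ be the average of the two. It is Hermitian, and it equals $\operatorname{Re}v_0$ on pairs of self-adjoint elements. The truncated families therefore show that $\|v\|_\nc>1-\varepsilon$.
\end{proof}

\section{Two consequences}\label{sec:apps}

\subsection{Quantum XOR games}

A quantum XOR game \cite{RV} is described by a Hermitian matrix $M$ of trace norm at most $1$. Its entangled bias $\bias^*(M)$ is the supremum of $\langle\xi,(u_M)_d(X,Y)\xi\rangle$ over all $d$, unit vectors $\xi$ and self-adjoint unitaries $X,Y$. Requiring $\xi$ to be maximally entangled defines $\bias^{me}(M)$. The two semidefinite relaxations of \cite{RV}, denoted there by $\omega^{os}$ and $\omega^{nc}$, are $\|u_M\|_\mu$ and $\|u_M\|_\nc$.

\begin{cor}\label{cor:XOR}
Over all nonzero quantum XOR games,
\[
\sup_M\frac{\|u_M\|_\mu}{\bias^*(M)}=\sup_M\frac{\|u_M\|_\nc}{\bias^{me}(M)}=\frac\pi2 .
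\]
\end{cor}

\begin{proof}
By Theorem \ref{thm:GT}, it is enough to recall why $\bias^*(M)=\|u_M\|_\jcb$ and $\bias^{me}(M)=\|u_M\|_\tb$. In each case the bias is clearly at most the norm.

Conversely, let $X,Y$ be contractions and $\xi,\xi'$ unit vectors. Use the self-adjoint contractions $\big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big)$ and $\big(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\big)$ with the state $(|11\rangle\xi+|22\rangle\xi')/\sqrt2$. Since $u_M$ is Hermitian, they attain $\operatorname{Re}\langle\xi,(u_M)_d(X,Y)\xi'\rangle$. The new state is maximally entangled if $\xi=\xi'$ is. A phase can be absorbed into $X$, and self-adjoint contractions are convex combinations of self-adjoint unitaries.
\end{proof}

\subsection{Irreducible subfactors}

Let $\cN\subset\cM$ be an inclusion of finite factors with $\cN'\cap\cM=\C$. Wan and Wu \cite{WW} define its Grothendieck constant as the supremum of $\|S\|_{2\to2}/\|S\|_{\infty\to1}$ over the nonzero bounded $\cN$-bimodule operators $S$ on $L_2(\cM)$. They prove that it is at most $\pi/2$. In \cite[Section 3.1]{WW} they conjecture that its supremum over all such inclusions equals $\pi/2$.

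\begin{cor}\label{cor:WW}
There is an irreducible inclusion of $\mathrm{II}_1$ factors whose Grothendieck constant is exactly $\pi/2$.
\end{cor}

\begin{proof}
Let $\cG$ be the group of finitely supported permutations of the natural numbers. It is amenable, and its nontrivial conjugacy classes are infinite. Let $\cG$ act on $\Gamma=\Gamma_\cG$ by $\alpha_g(s_h)=s_{gh}$. Put $\cM=\Gamma\rtimes\cG$, and let $\cN$ be generated by the canonical unitaries $U_g$.

Conjugation by the $U_h$ permutes the orthonormal basis $(e_wU_g)$ of $L_2(\cM)$. Every orbit except that of $1$ is infinite. Hence $\cN'\cap\cM=\C$, and both algebras are $\mathrm{II}_1$ factors.

Since $T$ commutes with the action, $S(e_wU_g)=(Te_w)U_g$ defines an $\cN$-bimodule operator with $\|S\|_{2\to2}=1$. It remains to show that $|\tau(S(x)y)|\le2/\pi$ for all contractions $x,y\in\cM$. By Kaplansky density we may assume that $x=\sum x_gU_g$ and $y=\sum y_gU_g$ are finite sums.

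For a finite set $F\subset\cG$ put $x^F=\big(\alpha_g^{-1}(x_{gh^{-1}})\big)_{g,h\in F}$, and define $y^F$ in the same way. These matrices are compressions of $x$ and $y$ in the regular representation, so they are contractions. A direct computation gives
\[
\frac1{|F|}\,\tau_{|F|}\big(T(x^F)y^F\big)=\sum_{k\in\cG}\frac{|F\cap kF|}{|F|}\,\tau\big(T(x_k)\,\alpha_k(y_{k^{-1}})\big).
\]
By Theorem \ref{thm:T} with $a=b=1$, the left side has modulus at most $2/\pi$. Along a F\o lner sequence the right side tends to $\tau(S(x)y)$. So the constant of this inclusion is at least $\pi/2$, and equality follows from \cite[Theorem 3.1]{WW}.
\end{proof}

\end{document}
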